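\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FDR}{\mathrm{FDR}}
\newcommand{\FNR}{\mathrm{FNR}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Norm}{\mathcal{N}}
\newcommand{\sigs}{\mathcal{H}_1}
\newcommand{\disc}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}

\title{Sharp lower bounds in multiple testing under Gaussian dependence:\\ A framework based on low-dimensional proxies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The achievable combinations of false discovery rate (FDR) and false non-discovery rate (FNR) are well understood for independent statistics. Under dependence, lower bounds have either restricted the procedure or imposed special structure on the covariance. We determine the optimal tradeoff, over all procedures, for rare and weak signals in Gaussian noise. We assume only that the covariance matrix and its inverse have bounded diagonals, so the condition number may be polynomial and every row may have polynomially many strong partial correlations. With $m$ signals among $n$ hypotheses, the answer at almost every sparsity exponent is a rule for one hypothesis at a time: a signal can be discovered precisely when some $n^{o(1)}$ linear statistics carry $\log(n/m)$ nats of evidence about it. The same proxies determine the exponents of the posterior inclusion probabilities in sparse regression with an arbitrary normalized design. As applications, we obtain an all-or-nothing law for stationary noise, an explicit non-monotone boundary for multiway arrays, and the optimal list size for variable screening. The main tool is a structure theorem for arbitrary configurations of vectors.
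\end{abstract}

\section{Introduction}

Since the work of Benjamini and Hochberg~\cite{BH}, many procedures have been shown to control the FDR. Much less is known about how many signals must be missed as a result, particularly when the statistics are dependent. Rabinovich, Jordan and Wainwright~\cite{RJW} called for a general meta-theorem that would play the role of Fano's method for this question. They gave one for procedures that reject the largest statistics, by replacing random counts with deterministic proxies, and left the sharpness of their bounds open.

Under dependence, the restriction to such procedures is a real one. A procedure can predict the noise in one statistic from the others, and so find signals that are far from the top of the list. To do so it must work out which of the other statistics contain signals, and these decisions depend on one another. The usual way to get a lower bound is to let an oracle reveal the labels of all but a few hypotheses. That method can be sharp when the interactions between hypotheses are sparse. In general it gives the wrong boundary, as Section~\ref{SecArray} shows.

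This paper gives a meta-theorem that applies to every procedure and comes with a matching upper bound. To each hypothesis we attach one deterministic number: the largest Kullback--Leibler divergence between its alternative and its null that survives in a low-dimensional linear summary of the data. Theorem~\ref{ThmMain} says that the optimal FNR is the fraction of hypotheses for which this number is below $\log(n/m)$. It is not surprising that a large divergence makes discovery possible. The substance is the converse, which says that nothing is gained at first order by decoding all the hypotheses jointly. It holds with no sparsity, decay, incoherence or randomness assumption on the covariance.

\paragraph{Related work.}
For independent statistics, Arias-Castro and Chen~\cite{AC} and Rabinovich et al.~\cite{RRJW} found the boundary and the rates for thresholding rules. Abraham, Castillo and Roquain~\cite{ACR} obtained the sharp minimax risk over all procedures. Nie and Wu~\cite{NW} found the optimal tradeoff in the dense two-group model, with an extension to weak dependence.

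Closest to our results is the work on rare and weak signals with correlated designs. It includes innovated higher criticism~\cite{HJ}, UPS~\cite{JJ} and its testing version~\cite{JZ}, graphlet screening~\cite{JZZ}, and covariate assisted screening~\cite{KJF}. These papers obtain optimal boundaries, and several obtain error exponents, which we do not. They require the Gram or precision matrix to have decaying entries, to have few large entries per row, or to become sparse after filtering. We borrow from~\cite{JZZ} the principle that only boundedly many signals interact with a given coordinate. The new difficulty is that those signals can be chosen in polynomially many ways.

For Gaussian random designs, Reeves, Xu and Zadik~\cite{RXZ} proved an all-or-nothing law for support recovery. For arbitrary designs with a random support, Chandrasekaran, Meka and Stavropoulos~\cite{CMS} gave an efficient algorithm whose prediction error is optimal up to polynomial factors. To our knowledge, the sharp boundary for a general covariance or design has not been characterized before.

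Our structure theorem, Lemma~\ref{LemShared}, draws on the relation between large eigenvalues and small non-expanding sets found by Arora, Barak and Steurer~\cite{ABS}, and on its connection with hypercontractivity~\cite{BBH}. Its form was suggested by the decomposition of interpretable Hilbert spaces due to Chevalier and Hrushovski~\cite{CH}. We use none of these results in the proof.

\section{Background and problem formulation}

\subsection{Multiple testing and error rates}

Let $H\in\{0,1\}^n$ be the vector of labels, and let $\sigs=\{i:H_i=1\}$ be the set of signals. A \emph{procedure} is any measurable, possibly randomized, map from the data to a set $\disc\subseteq[n]$. As in~\cite{AC,RJW}, its error rates are
\[
\FDR=\E\,\frac{|\disc\setminus\sigs|}{|\disc|\vee1},
\qquad
\FNR=\E\,\frac{|\sigs\setminus\disc|}{|\sigs|\vee1}.
\]

\subsection{Model structure}

We use the rare and weak calibration
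\[
L=\log n,\qquad \eps=n^{-s},\qquad m=n\eps,\qquad \mu=\sqrt{2rL}.
\]
The labels are independent Bernoulli$(\eps)$ variables, and expectations include the labels. Procedures may use all parameters of the model, so our lower bounds also apply when these are unknown.

\begin{description}
\item[Dependent Gaussian model.] We observe $X=\mu H+W$, where $W\sim\Norm(0,\Sigma)$ is independent of $H$. With $\Omega=\Sigma^{-1}$, we assume that for a constant $v$,
\begin{equation}\label{EqAssume}
\Sigma_{ii}\le1\quad\text{and}\quad\Omega_{ii}\le v\qquad\text{for all }i.
\end{equation}
The second condition says that each noise variable has conditional variance at least $1/v$ given all the others. Both $\Sigma$ and $\Omega$ may have eigenvalues of order $n$.

\item[Linear model.] We observe $Y=\mu MH+Z$, where $Z$ is standard Gaussian and independent of $H$. The matrix $M$ has any number of rows, and each of its $n$ columns has squared norm at most $v$. We write $\Omega=M^\top M$, which may be singular.
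\end{description}
The first model is a special case of the second, with $M=\Omega^{1/2}$ and $Y=MX$.

We write $\P_i$ and $\P_i^0$ for the laws given $H_i=1$ and given $H_i=0$, and $\E_i$ for expectation under $\P_i$. The posterior inclusion probability is $\pi_i=\P(H_i=1\mid Y)$. The orthogonal projection onto a subspace $U$ is $P_U$. Mutual information and entropy are $I(\cdot\,;\cdot)$ and $\Ent(\cdot)$.

\section{Main results}

\subsection{Matching bounds based on deterministic proxies}

\subsubsection{Defining the proxies}

For an integer $d\ge1$, define
\begin{equation}\label{EqProxy}
D_i^{(d)}(r)=\frac1L\,\sup_{B}\ \KL\big(\text{law of $BY$ under }\P_i\ \big\|\ \text{law of $BY$ under }\P_i^0\big),
\end{equation}
where $B$ ranges over matrices with $d$ rows. The other labels are not revealed, so they act as part of the noise. In the dependent Gaussian model,
\begin{equation}\label{EqSandwich}
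r/\Sigma_{ii}\ \le\ D_i^{(d)}(r)\ \le\ r\,\Omega_{ii}.
\end{equation}
The left side comes from the marginal statistic $X_i$, and the right side from an oracle that reveals the other labels.

We fix an arbitrarily small $\gamma>0$, put $D_i=D_i^{(\lfloor n^\gamma\rfloor)}$, and define the proxy for the FNR by
\[
\beta^*(r)=\frac1n\,\big|\{i: D_i(r)<s\}\big|.
\]

The results exclude a small set of sparsity exponents. Call a set $\mathcal E\subset(0,1)$ \emph{$\eta$-exceptional} if its Lebesgue measure is at most $\eta$ and each of its points lies within $\eta$ of $\log_n\lambda$ for some positive eigenvalue $\lambda$ of $\Omega$. In particular, $s\notin\mathcal E$ whenever $\|\Omega\|<n^{s-\eta}$.

\subsubsection{The underlying intuition}

The prior odds against a hypothesis are $n^s$, so discovery needs $sL$ nats of evidence. The proxy $D_i$ measures how unlikely it is that noise and other signals imitate signal $i$ inside a small subspace. One might expect a joint analysis to do much better, since an imitating signal also leaves traces outside that subspace.

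We show that it does not, by a counting argument. Cut each imitating signal down to the \emph{piece} that lies in the subspace. If signal $i$ is easy to imitate, then it has a short description as a combination of such pieces. Describing every signal in this way bounds the total information $I(H;Y)$ by the sum of the local divergences. That sum is also a lower bound on the total information. Hence, for a typical hypothesis, no evidence is left over.

For this description to be short, a piece must be nearly determined by the signal from which it is cut, although it also depends on the subspace doing the cutting. Lemma~\ref{LemShared} shows that this can be arranged for every configuration of vectors.

\subsubsection{The general theorem}

\begin{thm}\label{ThmMain}
Fix $v\ge1$ and $\gamma,\eta\in(0,1/2)$, and let $n\ge n_0(v,\gamma,\eta)$. For every $\Sigma$ satisfying~\eqref{EqAssume}, there is an $\eta$-exceptional set $\mathcal E$ such that the following hold for all $s\in[\eta,1-\eta]\setminus\mathcal E$ and $r\in[\eta,1]$.
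\begin{enumerate}
\item[(a)] Every procedure satisfies
\[
\FNR\ \ge\ (1-\FDR)\,\beta^*(r+\eta)-\eta .
\]
\item[(b)] For each $\alpha\in[0,1]$, some procedure satisfies
\[
\FDR\le\alpha+\eta\qquad\text{and}\qquad\FNR\le(1-\alpha)\,\beta^*(r-\eta)+\eta .
\]
\end{enumerate}
\end{thm}

Thus the optimal tradeoff is the line $\FNR=(1-\FDR)\beta^*(r)$, up to an arbitrarily small change in $r$. Its slope comes only from the option of rejecting everything with probability $\alpha$, a device also discussed in~\cite{NW}. For $\Sigma=\Id$ we have $D_i=r$, which gives the known boundary $r=s$.

Theorem~\ref{ThmMain} follows from a statement about the posterior that holds for every design.

\begin{thm}\label{ThmPosterior}
Fix $v\ge1$ and $\gamma,\eta\in(0,1/2)$, and let $n\ge n_0(v,\gamma,\eta)$. For every design $M$ in the linear model, there is an $\eta$-exceptional set $\mathcal E$ such that the following hold for all $s\in[\eta,1-\eta]\setminus\mathcal E$, $r\in[0,1]$ and $d\ge\lfloor n^\gamma\rfloor$. Write $\bar D_i=\min\{D_i^{(d)}(r),s\}$.
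\begin{enumerate}
\item[(a)] The posterior probability of a signal has a deterministic exponent:
\[
\frac1n\sum_i\E_i\Big|\frac{\log\pi_i}{L}+s-\bar D_i\Big|\le\eta .
\]
\item[(b)] The total information is the sum of the local contributions:
\[
\Big|\frac{I(H;Y)}{mL}-\frac1n\sum_i\bar D_i\Big|\le\eta .
\]
\item[(c)] There are events $G_i$, each determined by at most $n^\gamma$ linear functions of $Y$, such that $\P_i(G_i)\ge1-\eta$ for all $i$ and
\[
\frac1n\sum_i\Big|\frac{\log\P(G_i)}{L}+\bar D_i\Big|\le\eta .
\]
\end{enumerate}
\end{thm}

The value $d=n$ is allowed. So for most $i$, the capped divergence of the entire data set is already attained in dimension $n^\gamma$. Since $\gamma$ is arbitrary, it may tend to zero slowly. When $\|\Omega\|<n^{s-\eta}$, the proof shows that the linear functions in (c) can be taken to be coordinates of the innovated vector $M^\top Y$, which equals $\Omega X$ in the dependent Gaussian model.

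\subsection{Application 1: Stationary noise}

Call $\Sigma$ \emph{stationary} if it is invariant under a transitive group of permutations of $[n]$. This covers stationary processes on a cycle or a torus, whatever their spectral density. All the proxies then equal one function $D(r)$. Let $r^*=\inf\{r:D(r)\ge s\}$, which lies in $[s/\Omega_{11},\,s\Sigma_{11}]$ by~\eqref{EqSandwich}.

\begin{cor}\label{CorStationary}
In the setting of Theorem~\ref{ThmMain}, let $\Sigma$ be stationary. If $r<r^*-\eta$, every procedure has $\FDR+\FNR\ge1-\eta$. If $r>r^*+\eta$, some procedure has $\max\{\FDR,\FNR\}\le\eta$.
\end{cor}

This is immediate from Theorem~\ref{ThmMain}, because $D$ is nondecreasing and $\beta^*(r)=\mathbf 1\{D(r)<s\}$. There is thus no intermediate regime of partial discovery.

\subsection{Application 2: Arrays with accurately measured margins}\label{SecArray}

Fix an integer $k\ge2$ and a constant $c>0$. Index the hypotheses by the array $[g]^k$, so that $n=g^k$, and let
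\begin{equation}\label{EqArray}
\Omega=\Id+c\sum_{B}\mathbf 1_B\mathbf 1_B^\top,
\end{equation}
where $B$ ranges over the axis-parallel lines. This is the precision of the least squares estimate when each cell and each line total is measured separately. The variances are $1-O(1/g)$ and all correlations are $O(1/g)$.

\begin{cor}\label{CorArray}
Fix $s\in(0,1)\setminus\{1/k\}$ and $r\in(0,1]$. As $g\to\infty$, the minimum of $\FDR+\FNR$ over all procedures tends to $1$ if $r<r^*$ and to $0$ if $r>r^*$, where
\[
r^*=\begin{cases}s&\text{if }s<1/k,\\[2pt] \max\Big\{\dfrac{s}{1+ck},\ 1-(k-1)s\Big\}&\text{if }s>1/k.\end{cases}
\]
\end{cor}

Polynomially small correlations therefore move the boundary. Just above $s=1/k$, the boundary lies strictly between the two values suggested by~\eqref{EqSandwich}. It also decreases in $s$ there, so that rarer signals are easier to find.

\subsection{Application 3: Screening with an arbitrary design}

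Screening aims for a short list that contains most of the signals~\cite{FL}. In the linear model, let $F(x)=n^{-1}|\{i:D_i(r)<x\}|$.

\begin{cor}\label{CorScreen}
For $n\ge n_0(v,\gamma,\eta)$ and every design, there is an $\eta$-exceptional set $\mathcal E$ such that for $s\in[\eta,1-\eta]\setminus\mathcal E$, $r\in[0,1]$ and $x\in[\eta,s]$,
\[
F(s-x-\eta)-\eta\ \le\ \inf\big\{\FNR:\ \E|\disc|\le mn^x\big\}\ \le\ F(s-x+\eta)+\eta .
\]
\end{cor}

\section{Proofs}

Throughout, $o(\cdot)$ and $O(\cdot)$ refer to $n\to\infty$ with the accuracy parameters fixed. They are uniform in the design, in $s$ and $r$, and in the index $i$.

\subsection{Technical tools}

The first tool is the structure theorem. It concerns vectors and subspaces only.

\begin{lem}[Shared subspaces]\label{LemShared}
For each $\gamma\in(0,1)$ there is $\gamma'\in(0,\gamma)$ such that the following holds for large $n$. Let $a_1,\dots,a_n$ be vectors of norm at most $1$ in a Euclidean space, and let $U_1,\dots,U_n$ be subspaces of dimension at most $n^{\gamma'}$. Then there are
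\begin{itemize}
\item an indexed family $\mathcal V$ of subspaces, each spanned by at most $n^\gamma$ of the vectors $a_j$, and
\item lists $\mathcal A_i\subseteq\mathcal V$ and $\mathcal B_j\subseteq\mathcal V$, for $i,j\in[n]$, each of size at most $n^\gamma$,
\end{itemize}
such that for every pair $(i,j)$, some $V\in\mathcal A_i\cap\mathcal B_j$ satisfies
\begin{equation}\label{EqShared}
\|P_{U_i}(a_j-P_Va_j)\|\le n^{-\gamma'/4}.
\end{equation}
\end{lem}

Taking $V=U_i$ would satisfy~\eqref{EqShared} with short lists $\mathcal A_i$, and taking $V=\mathrm{span}(a_j)$ would do so with short lists $\mathcal B_j$. The point is that both kinds of list can be short at once.

The second tool is the standard device of splitting a Gaussian observation by adding noise.

\begin{lem}[Splitting]\label{LemSplit}
In the dependent Gaussian model, an observation at strength $r+r'$ can be converted into observations $X^{(1)}$ and $X^{(2)}$ at strengths $r$ and $r'$ that are independent given $H$. Moreover, $D_i^{(d)}$ is nondecreasing in $r$, and
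\[
D_i^{(d+1)}(r+r')\ge D_i^{(d)}(r)+r'.
\]
\end{lem}

Both lemmas are proved in Appendix~\ref{AppTools}.

\subsection{Proof of Theorem~\ref{ThmPosterior}}

Let $\eta_0\in(0,\eta)$ be a small constant, chosen at the end in terms of $\eta$ and $v$. Put
\[
K=2v,\qquad \delta=\frac{\eta_0^2}{4v},\qquad q=\Big\lceil\frac{12}{\delta}\Big\rceil,\qquad \gamma_*=\min\Big\{\gamma,\frac\delta8,\frac{\eta_0}{q}\Big\},
\]
and choose an integer $T$ with $q(q+1)K/\sqrt T\le\eta_0/2$.

We use two standard facts about mutual information. It is subadditive over orthogonal components of $Y$, because these are independent given $H$. Also, by the maximum entropy property of the Gaussian, for every subspace $F$,
\begin{equation}\label{EqMaxEnt}
I(H;P_FY)\le\tfrac12\log\det(\Id+\eps\mu^2P_FMM^\top P_F).
\end{equation}

\paragraph{Step 1: Removing the top of the spectrum.}
The eigenvalues $\lambda_1,\dots,\lambda_n$ of $\Omega$ sum to at most $vn$. Define
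\[
\omega(s)=\frac1n\sum_k\lambda_k\,\mathbf 1\{n^{s-2\delta}<\lambda_k\le n^{s+2\delta}\},
\qquad \mathcal E=\{s\in(0,1):\omega(s)>\eta_0\}.
\]
Since $\int\omega(s)\,ds\le4\delta v=\eta_0^2$, the set $\mathcal E$ is $\eta$-exceptional. Fix $s\notin\mathcal E$.

Let $Y^\circ$ be the projection of $Y$ onto the eigenvectors of $MM^\top$ with eigenvalue at most $n^{s-2\delta}$. Working inside their span, write $Y^\circ=AH+Z$, and let $a_j$ be the columns of $A$. For large $n$,
\begin{equation}\label{EqLow}
\|a_j\|^2\le KL,\qquad \eps\|A\|^2\le n^{-\delta}.
\end{equation}
The eigenvalues counted in $\omega(s)$ contribute at most $\eta_0mL$ to~\eqref{EqMaxEnt}. There are at most $vmn^{-2\delta}$ larger ones, and each contributes $O(L)$. Hence
\begin{equation}\label{EqReduce}
I(H;Y)\le I(H;Y^\circ)+2\eta_0mL .
\end{equation}

\paragraph{Step 2: Local subspaces and pieces.}
Define $\gamma_{T-1}=\gamma_*/3$ and $\gamma_{t-1}=\gamma'(\gamma_t)/3$, where $\gamma'(\cdot)$ is given by Lemma~\ref{LemShared}. Start from $U_i^0=\mathrm{span}(a_i)$. For $t=0,\dots,T-1$, apply Lemma~\ref{LemShared} with parameter $\gamma_t$ to the vectors $a_j/\sqrt{KL}$ and the subspaces $U_i^t$. Let $U_i^{t+1}$ be the span of $U_i^t$ and all members of the resulting list $\mathcal A_i^t$. Its dimension is at most $n^{3\gamma_t}$, so the next application is legitimate.

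Put $U_i=U_i^T$. Let $\mathcal A_i$ and $\mathcal B_j$ be the disjoint unions of the lists over the $T$ levels. Then $\dim U_i$, $|\mathcal A_i|$ and $|\mathcal B_j|$ are all at most $n^{\gamma_*}$.

For each $(t,i,j)$, fix a subspace $V=V(t,i,j)$ as in the lemma, and define the \emph{piece} $b_{ij}^t=P_Va_j$. It satisfies
\begin{equation}\label{EqPiece}
b_{ij}^t\in U_i^{t+1},\qquad \|P_{U_i^t}(a_j-b_{ij}^t)\|=o(\sqrt L).
\end{equation}
The \emph{neighbors} of $i$ are $N_i=\{j:\|P_{U_i}a_j\|>n^{-\delta/4}\}$. By~\eqref{EqLow},
\begin{equation}\label{EqNeighbors}
\eps\sum_j\|P_{U_i}a_j\|^2\le n^{\gamma_*-\delta},
\qquad\text{so that}\qquad \eps|N_i|\le n^{-\delta/4}.
\end{equation}

For $J\subseteq N_i$, put $b_{iJ}^t=\sum_{j\in J}b_{ij}^t$. Define the finite measures
\[
Q_i^t=\sum_{J\subseteq N_i,\ |J|\le q}\eps^{|J|}\,\Norm(b_{iJ}^t,\Id),
\qquad Q_i=\sum_{t<T}Q_i^t .
\]
Let $\Lambda_i$ be the logarithm of the density of $\Norm(a_i,\Id)$ with respect to $Q_i$. Put
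\[
\kappa_i=\E\,\Lambda_i(a_i+Z),\qquad
G_i=\{\Lambda_i(Y^\circ-\E Y^\circ)>\kappa_i-\eta_0L\},\qquad
k_i=\log\frac1{\P(G_i)} .
\]
The event $G_i$ depends only on $P_{U_i}Y^\circ$. The next two lemmas show that the same numbers $\kappa_i$ govern both the local tests and the total information.

\begin{lem}\label{LemTest}
We have $\P_i(G_i)=1-o(1)$, and $k_i\ge\kappa_i-3\eta_0L$ for large $n$.
\end{lem}

\begin{lem}\label{LemCode}
For large $n$, we have $I(H;Y^\circ)\le\eps\sum_i\kappa_i+2\eta_0mL$.
\end{lem}

They are proved in Sections~\ref{SecTest} and~\ref{SecCode}.

\paragraph{Step 3: No evidence is left over.}
Let $\ell_i=\log(\pi_i/\eps)$, the log likelihood ratio of $Y$ between $\P_i$ and $\P$. The labels are independent, so $I(H;Y)\ge\sum_iI(H_i;Y)\ge\eps\sum_i\E_i\ell_i$. Together with~\eqref{EqReduce} and the two lemmas, this gives
\begin{equation}\label{EqSqueeze}
\eps\sum_i\E_i\ell_i\ \le\ I(H;Y)\ \le\ \eps\sum_ik_i+7\eta_0mL .
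\end{equation}

A change of measure gives, for $x>0$,
\[
\P_i(G_i\cap\{\ell_i<k_i-x\})\le e^{-x}\qquad\text{and}\qquad\P_i(\ell_i<-x)\le e^{-x}.
\]
Also $k_i\le sL+\log2$, because $\P(G_i)\ge\eps\P_i(G_i)$. Therefore
\[
\E_i(k_i-\ell_i)_+\le2+k_i\P_i(G_i^c)=o(L).
\]
Setting $e_i=\E_i|\ell_i-k_i|/L$, we conclude from~\eqref{EqSqueeze} that
\begin{equation}\label{EqAverage}
\frac1n\sum_ie_i\le8\eta_0 .
\end{equation}

It remains to compare $k_i/L$ with $\bar D_i$. Data processing through the event $G_i$ gives
\[
L\,D_i^{(d)}\ge\P_i(G_i)\log\frac1{\P_i^0(G_i)}-\log2\ge k_i-o(L).
\]
Hence $\bar D_i\ge k_i/L-o(1)$.

For the other direction, let $h_i$ be the log likelihood ratio of $Y$ between $\P_i$ and $\P_i^0$, so that $LD_i^{(d)}\le\E_ih_i$. We have
\[
\ell_i=h_i-\log(1-\eps+\eps e^{h_i})\ge\min\{h_i,sL\}-\log2 .
\]
Data processing for the $\chi^2$ divergence gives $\E_ie^{h_i}\le e^{KL}$, and so $\E_i(h_i-KL)_+\le1$. It follows that
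\[
\E_ih_i\le\E_i\ell_i+KL\,\P_i(h_i>sL)+2 .
\]
Suppose that $k_i\le(s-\sqrt{\eta_0})L$. Then $h_i>sL$ forces $\ell_i-k_i\ge\sqrt{\eta_0}L/2$, which has $\P_i$-probability at most $2e_i/\sqrt{\eta_0}$. In the opposite case, $\bar D_i\le s\le k_i/L+\sqrt{\eta_0}$. In both cases,
\[
\bar D_i\le k_i/L+\sqrt{\eta_0}+(1+2K/\sqrt{\eta_0})\,e_i+o(1).
\]

By~\eqref{EqAverage}, the average of $|\bar D_i-k_i/L|$ is thus at most $C\sqrt{\eta_0}$, where $C$ depends only on $v$. For small $\eta_0$ this proves (c). Combined with~\eqref{EqAverage} it proves (a), and combined with~\eqref{EqSqueeze} it proves (b). \qed

\subsubsection{Proof of Lemma~\ref{LemTest}}\label{SecTest}

Fix $i$, and write $P^t=P_{U_i^t}$ and $\bar Y=Y^\circ-\E Y^\circ$. Let $\Lambda^t$ be defined like $\Lambda_i$, with $Q_i^t$ in place of $Q_i$. Then $\Lambda_i\le\Lambda^t$, and $\Lambda^t(y)$ depends only on $P^{t+1}y$. The gradient of each of these functions is $a_i$ minus a convex combination of vectors $b^t_{iJ}$. All of them are therefore Lipschitz with constant $(q+1)\sqrt{KL}$.

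\paragraph{Under the alternative.}
By~\eqref{EqNeighbors}, $\E_i\|P_{U_i}(\bar Y-a_i-Z)\|^2=o(1)$. The Lipschitz bound and the Gaussian Poincar\'e inequality give $\E_i|\Lambda_i(\bar Y)-\kappa_i|=O(\sqrt L)$. Hence $\P_i(G_i)\to1$.

\paragraph{Under the marginal law.}
Let $J=\sigs\cap N_i$. By~\eqref{EqNeighbors}, $\P(|J|>q)\le(\eps|N_i|)^q\le n^{-3}$. We can write
\[
P_{U_i}\bar Y=P_{U_i}\Big(Z+\sum_{j\in J}a_j\Big)+\sum_{j\notin N_i}(H_j-\eps)P_{U_i}a_j-\eps\sum_{j\in N_i}P_{U_i}a_j .
\]
The last term has norm $o(1)$. To bound the middle term we use Bernstein's inequality in Hilbert space~\cite{Pin}. It states that if independent centered vectors have norms at most $b$ and total second moment at most $\sigma^2$, then their sum has norm at least $x$ with probability at most $2\exp\{-x^2/(2\sigma^2+2bx/3)\}$. Here $b=n^{-\delta/4}$ and $\sigma^2\le n^{-\delta/2}$. So the middle term has norm at most $1$, except with probability $n^{-3}$.

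Suppose that $|J|\le q$, and put $\Delta_j^t=(P^{t+1}-P^t)a_j$. These increments are orthogonal in $t$. Hence some level $t=t(J)$ has $\sum_{j\in J}\|\Delta_j^t\|^2\le qKL/T$.

Fix this level and $j\in J$, and let $x=P^{t+1}a_j-b_{ij}^t$. Because $b_{ij}^t$ is the projection of $a_j$ onto a subspace of $U_i^{t+1}$, we have $x\perp b_{ij}^t$. By~\eqref{EqPiece},
\[
\|x\|^2=\langle x,P^ta_j\rangle+\langle x,\Delta_j^t\rangle\le o(L)+\|x\|\,\|\Delta_j^t\| .
\]
So $\|x\|\le\|\Delta_j^t\|+o(\sqrt L)$. Summing over $j\in J$, we find that outside an event of probability $2n^{-3}$,
\[
\|P^{t+1}(\bar Y-Z-b_{iJ}^t)\|\le q\sqrt{KL/T}+o(\sqrt L).
\]
By the Lipschitz bound and the choice of $T$, it follows that $\Lambda_i(\bar Y)\le\Lambda^t(Z+b_{iJ}^t)+\eta_0L$.

The set $J$ is independent of $Z$, and it takes any given value $J_0$ with probability at most $\eps^{|J_0|}$. Therefore
\[
\P(G_i)\le2n^{-3}+\sum_{t<T}Q_i^t\{\Lambda^t>\kappa_i-2\eta_0L\}\le2n^{-3}+Te^{2\eta_0L-\kappa_i},
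\]
where the last step uses $\int e^{\Lambda^t}dQ_i^t=1$. Since $\P(G_i)\ge\eps/2\ge4n^{-3}$, the term $2n^{-3}$ can be absorbed into the left side. This gives $k_i\ge\kappa_i-2\eta_0L-\log(2T)$. \qed

\subsubsection{Proof of Lemma~\ref{LemCode}}\label{SecCode}

We describe each signal by a random set of pieces. The accounting is the variational, or bits-back, coding bound~\cite{HvC}.

\paragraph{Discarding overused directions.}
Call a subspace $V$ \emph{popular} if it belongs to more than $1/\eps$ of the lists $\mathcal A_i$. At most $mn^{\gamma_*}$ subspaces are popular. Let $F$ be the span of the popular subspaces and of the eigenvectors of $\eps\sum_iP_{U_i}$ with eigenvalue above $n^{-\gamma_*}$. This operator has trace at most $mn^{\gamma_*}$, so $\dim F\le2mn^{2\gamma_*}$. By~\eqref{EqMaxEnt} and~\eqref{EqLow},
\[
I(H;P_FY^\circ)\le mn^{2\gamma_*-\delta}=o(m).
\]
It therefore suffices to bound $I(H;\Pi Y^\circ)$, where $\Pi$ is the projection onto $F^\perp$. Let $\phi$ be the standard Gaussian density on $F^\perp$.

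Call $(t,J)$ \emph{allowed} for $i$ if $J\subseteq N_i$, $|J|\le q$, and no $V(t,i,j)$ with $j\in J$ is popular. Define
\[
f_i(y)=\sum_{(t,J)\text{ allowed}}\eps^{|J|}\phi(y-\Pi b_{iJ}^t).
\]
Pieces in popular subspaces vanish under $\Pi$. The image of $Q_i$ under $\Pi$ thus has density at most $(1+\eps)^{|N_i|}f_i\le2f_i$. Data processing for relative entropy is valid for any finite reference measure, and it gives
\begin{equation}\label{EqProjected}
\E\log\frac{\phi(\Pi Z)}{f_i(\Pi a_i+\Pi Z)}\le\kappa_i+\log2 .
\end{equation}

\paragraph{The description.}
Given $Z$, draw an allowed pair $c_i=(t_i,J_i)$ for each $i$, independently of each other and of $H$, with probabilities
\[
\nu_i(t,J)=\frac{\eps^{|J|}\phi(\Pi a_i+\Pi Z-\Pi b_{iJ}^t)}{f_i(\Pi a_i+\Pi Z)} .
\]
Let $\xi_i=\Pi(a_i-b_{iJ_i}^{t_i})$. In this notation,~\eqref{EqProjected} reads
\begin{equation}\label{EqPerSignal}
\E\Big[\log\frac{\nu_i(c_i)}{\eps^{|J_i|}}+\langle Z,\xi_i\rangle+\frac{\|\xi_i\|^2}2\Big]\le\kappa_i+\log2 .
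\end{equation}

A \emph{token} is a pair $(j,V)$ with $V\in\mathcal B_j$, and its value is $\Pi P_Va_j$. There are at most $n^{1+\gamma_*}$ tokens. Signal $i$ emits the tokens $(j,V(t_i,i,j))$ for $j\in J_i$. Let $\mathcal P$ be the multiset of tokens emitted by all the signals, and let $x(\mathcal P)$ be the sum of their values. Then
\[
\Pi Y^\circ-x(\mathcal P)=\Pi Z+\sum_{i\in\sigs}\xi_i .
\]

Let $\mathbb Q$ be the law on multisets under which the tokens have independent Poisson multiplicities with mean $\eps n^{-\gamma_*}$. Define the probability density $f(y)=\sum_{\mathcal P}\mathbb Q(\mathcal P)\phi(y-x(\mathcal P))$. For any probability density $f$, we have $I(H;\Pi Y^\circ)\le\E\log\{\phi(\Pi Z)/f(\Pi Y^\circ)\}$. Bounding $-\log f$ by Jensen's inequality, with the conditional law of $\mathcal P$ given $(H,Z)$ as the weights, yields
\begin{equation}\label{EqVariational}
I(H;\Pi Y^\circ)\le-\Ent(\mathcal P\mid H,Z)+\E\log\frac1{\mathbb Q(\mathcal P)}
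+\E\Big[\sum_{i\in\sigs}\langle Z,\xi_i\rangle+\frac12\Big\|\sum_{i\in\sigs}\xi_i\Big\|^2\Big].
\end{equation}

\paragraph{The entropy terms.}
Let $n_V$ be the number of signals $i$ with $V\in\mathcal A_i$. Let $R=\sum_{(j,V)\in\mathcal P}\log n_V$, counted with multiplicity. A token emitted by $i$ is chosen independently of $H$, and its subspace is not popular. So, given $c_i$ and $H_i=1$, its count $n_V$ has mean at most $2$. Hence $\E R\le qm\log2$.

Given $\mathcal P$ and $H$, we can recover $(c_i)_{i\in\sigs}$ from the levels $t_i$ and the name of the signal that emitted each token. A token $(j,V)$ has at most $n_V$ possible emitters. Therefore
\[
-\Ent(\mathcal P\mid H,Z)\le\E\sum_{i\in\sigs}\log\nu_i(c_i)+m\log T+\E R .
\]
The multiplicity of $(j,V)$ is also at most $n_V$, and the Poisson means sum to at most $m$. Therefore
\[
\E\log\frac1{\mathbb Q(\mathcal P)}\le m+\E\sum_{i\in\sigs}|J_i|\Big(\log\frac1\eps+\gamma_*L\Big)+\E R .
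\]

\paragraph{The cross terms.}
Let $u_i=\E[a_i-b_{iJ_i}^{t_i}\mid Z]$. This vector lies in $U_i$ and has norm $O(\sqrt L)$. By conditional independence,
\[
\E\Big[\sum_{i\ne i'}H_iH_{i'}\langle\xi_i,\xi_{i'}\rangle\,\Big|\,Z\Big]\le\Big\|\eps\sum_i\Pi u_i\Big\|^2 .
\]
For a unit vector $z\in F^\perp$, the Cauchy--Schwarz inequality and the definition of $F$ give
\[
\Big(\eps\sum_i\langle z,u_i\rangle\Big)^2\le\Big(\eps\sum_i\|P_{U_i}z\|^2\Big)\Big(\eps\sum_i\|u_i\|^2\Big)\le n^{-\gamma_*}\,O(mL)=o(m).
\]

Substituting these bounds into~\eqref{EqVariational} and using~\eqref{EqPerSignal}, we obtain
\[
I(H;\Pi Y^\circ)\le\eps\sum_i\kappa_i+q\gamma_*mL+O(m).
\]
Since $q\gamma_*\le\eta_0$, the lemma follows. \qed

\subsection{Proof of Theorem~\ref{ThmMain}}

Let $d=\lfloor n^\gamma\rfloor$ and $\eta_1=\eta^2/20$. Apply Theorem~\ref{ThmPosterior} with $(\gamma/2,\eta_1)$ in place of $(\gamma,\eta)$, and take its exceptional set. We repeatedly use $\E\big||\sigs|/m-1\big|=o(1)$, which implies that every procedure has
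\begin{equation}\label{EqFNR}
\FNR=\E|\sigs\setminus\disc|/m+o(1).
\end{equation}

\paragraph{Lower bound.}
Let $\mathcal U=\{i:D_i(r+\eta)<s\}$ and $\mathcal O=\{i:\pi_i\le n^{-\eta/2}\}$. By Lemma~\ref{LemSplit}, each $i\in\mathcal U$ has $D_i^{(d-1)}(r)<s-\eta$. Theorem~\ref{ThmPosterior}(a) in dimension $d-1$, together with Markov's inequality, gives
\[
\E|(\sigs\cap\mathcal U)\setminus\mathcal O|\le2\eta_1m/\eta .
\]

Fix a procedure, and let $\Gamma=\{|\disc|\le mL\}$. Off $\Gamma$, the false discovery proportion is at least $1-|\sigs|/(mL)$. Hence $\P(\Gamma^c)\le\FDR+1/L$. Conditioning on the data and the procedure's randomization,
\[
\E\big[\mathbf 1_\Gamma\,|\disc\cap\sigs\cap\mathcal O|\big]=\E\Big[\mathbf 1_\Gamma\sum_{i\in\disc\cap\mathcal O}\pi_i\Big]\le mLn^{-\eta/2}=o(m).
\]
Finally, $|\sigs\cap\mathcal U|$ has mean $m\beta^*(r+\eta)$ and variance at most $m$. So~\eqref{EqFNR} gives
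\[
\FNR\ge\P(\Gamma)\,\beta^*(r+\eta)-2\eta_1/\eta-o(1),
\]
which proves (a).

\paragraph{Upper bound.}
Split $X$ into $X^{(1)}$ at strength $r-\eta$ and $X^{(2)}$ at strength $\eta$. Let $G_i$ be the events of Theorem~\ref{ThmPosterior}(c) for $X^{(1)}$, and let $\mathcal D=\{i:\P(G_i)\le\eps n^{\eta/4}\}$. By that result,
\[
|\mathcal D|/n\ge1-\beta^*(r-\eta)-4\eta_1/\eta .
\]
If $|\mathcal D|<\eta n/2$, reject nothing. Then $\FDR=0$ and $\FNR\le1\le\beta^*(r-\eta)+\eta$.

Otherwise, reject those $i\in\mathcal D$ for which $G_i$ occurs and $X_i^{(2)}>\sqrt{\eta L}$. Given $H$, the last condition is independent of $G_i$. It has probability at most $n^{-\eta/2}$ for a null and probability $1-o(1)$ for a signal. Consequently,
\[
\E|\disc\setminus\sigs|\le mn^{-\eta/4},\qquad \E|(\sigs\cap\mathcal D)\setminus\disc|\le(\eta_1+o(1))m .
\]
With probability $1-o(1)$ we have $|\sigs\cap\mathcal D|\ge\eta m/4$. The false discovery proportion is then at most the sum of these two error counts divided by $\eta m/4$. Hence $\FDR\le4\eta_1/\eta+o(1)\le\eta$. By~\eqref{EqFNR}, $\FNR\le\beta^*(r-\eta)+\eta$.

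This proves (b) for $\alpha=0$. For general $\alpha$, reject everything with probability $\alpha$, and use this procedure otherwise. \qed

\subsection{Proof of Corollary~\ref{CorArray}}

The matrix $\Sigma$ is stationary and satisfies~\eqref{EqAssume} with $v=1+ck$. The eigenvalues of $\Omega$ are $1+cgj$ for $0\le j\le k$. So $s$ is not exceptional once $\eta$ is small and $g$ is large. Put
\[
\psi(r)=r+k\min\{cr,(s-1/k)_+\}.
\]
This function is strictly increasing, and $\psi(r^*)=s$. By Corollary~\ref{CorStationary}, it suffices to show that $D(r)\ge\psi(r)-o(1)$ and $\min\{D(r),s\}\le\psi(r)+o(1)$.

Let $M$ have one row $e_i^\top$ for each cell and one row $\sqrt c\,\mathbf 1_B^\top$ for each line, so that $M^\top M=\Omega$. The observation $Y=\mu MH+Z$ equals $MX$ plus independent noise, where $X=\Sigma M^\top Y$ follows our model. So $X$ and $Y$ have the same proxies and the same information about $H$.

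The $k+1$ coordinates of $Y$ that involve cell $i$ are independent given $H_i$, so their divergences add. The cell's own coordinate contributes $rL$. For a line $B$ through $i$ and a fixed $\rho\in(0,1)$, consider the event $\{Y_B>(1-\rho)\sqrt c\mu\}$. It has $\P_i$-probability $1-o(1)$ and $\P_i^0$-probability at most $g\eps+n^{-(1-\rho)^2cr}$. Letting $\rho\to0$ gives the lower bound on $D$.

For the upper bound, we use subadditivity of $I(H;Y)$ over the coordinates of $Y$. By~\eqref{EqMaxEnt}, the cells contribute at most $rmL$ in total, and each of the $kn/g$ lines contributes at most $g\eps crL$. Each line also contributes at most the entropy of a Binomial$(g,\eps)$ variable. This entropy is at most $g\eps\{(s-1/k)L+O(1)\}$ if $s>1/k$, and at most $\log(g+1)=o(g\eps L)$ if $s<1/k$. Thus $I(H;Y)\le(\psi(r)+o(1))mL$, and Theorem~\ref{ThmPosterior}(b) completes the proof. \qed

\subsection{Proof of Corollary~\ref{CorScreen}}

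Apply Theorem~\ref{ThmPosterior} with accuracy $\eta_1=\eta^2/20$. Let $\mathcal O=\{i:\pi_i\le n^{-x-\eta/2}\}$. A procedure with $\E|\disc|\le mn^x$ finds on average at most $mn^{-\eta/2}$ signals in $\mathcal O$. By part (a), the expected number of signals outside $\mathcal O$ with $D_i<s-x-\eta$ is at most $2\eta_1m/\eta$. With~\eqref{EqFNR}, this gives the lower bound.

For the upper bound, select $i$ when $G_i$ occurs and $\P(G_i)\le\eps n^x$. Then $\E|\disc|\le mn^x$. By part (c), at most $\eta_1n/\eta$ indices with $D_i\ge s-x+\eta$ fail the second condition. Each signal that satisfies it is selected with probability at least $1-\eta_1$. \qed

\section{Discussion}

We have shown that, for rare and weak Gaussian signals, the limits of all procedures are set by one deterministic low-dimensional proxy per hypothesis. The proof does not look for sparsity in the covariance. Lemma~\ref{LemShared} supplies the local structure that is needed in every model.

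The result has several limits. First, it is a first-order statement. It does not give polynomial rates of decay for the FDR and FNR, and so it does not decide whether the rates in~\cite{RJW} are sharp. Second, the bound on the diagonal of $\Omega$ is used throughout, and we do not know the answer without it. Third, we make no claim at the exceptional exponents, where a non-negligible share of the trace of $\Omega$ lies in eigenvalues near $n/m$. Compressed sensing with about $m\log n$ measurements is of this kind, and the threshold of~\cite{RXZ} for that problem comes from a global count of information. Finally, the optimal procedure knows $(\Sigma,s,r)$, and its error rates are averaged over the labels. Our construction of its subspaces is not an efficient algorithm, and the resulting $n_0$ is very large.

\appendix

\section{Proofs of technical tools}\label{AppTools}

\subsection{Proof of Lemma~\ref{LemShared}}

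The plan is to pass by duality to a probability distribution on pairs $(i,j)$. We tilt that distribution until it is hypercontractive, and show that a single subspace then works for most pairs.

Put $\zeta=\gamma/8$, $p=2/(1+\zeta)$, $p^*=2/(1-\zeta)$ and $\rho=p^*/p>1$. Choose an integer $k$ with $\rho^{-2k}\le\gamma/8$, and set $\gamma'=\gamma/(64k)$.

A \emph{block} is a triple $(A,B,V)$, where $A,B\subseteq[n]$ and $V$ is spanned by at most $n^\gamma$ of the vectors $a_j$. It \emph{serves} $(i,j)$ if $i\in A$, $j\in B$ and~\eqref{EqShared} holds. There are finitely many blocks, and every pair is served by at least one.

\paragraph{Step 1: Duality.}
We prove below the following claim. For every probability distribution $\nu$ on $[n]^2$, and all nonnegative measures $u_1,u_2$ on $[n]$ of mass at most $1$, some block satisfies
\begin{equation}\label{EqClaim}
\nu(\text{pairs served by the block})>n^{-\gamma/2}\big(u_1(A)+u_2(B)\big).
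\end{equation}

Consider the linear program that puts nonnegative weights on blocks so that each pair is served with total weight at least $1$. Its objective is to minimize the largest \emph{load}, where a load is the total weight of the blocks with $i\in A$ for some fixed $i$, or with $j\in B$ for some fixed $j$. The dual maximizes the mass of a measure $\nu'$ on pairs, subject to $\nu'(\text{served pairs})\le u_1(A)+u_2(B)$ for all blocks, where $u_1$ and $u_2$ have combined mass at most $1$. By the claim, the common value is at most $n^{\gamma/2}$.

Keep each block independently, with probability $\min\{1,3L\cdot\text{weight}\}$. A given pair is left unserved with probability at most $n^{-3}$. Let $\mathcal V$ be the family of subspaces of the kept blocks, indexed by those blocks. Let $\mathcal A_i$ consist of those with $i\in A$, and $\mathcal B_j$ of those with $j\in B$. Each list has expected size at most $3Ln^{\gamma/2}$. By the Chernoff bound and a union bound, with positive probability all pairs are served and all lists have size at most $n^\gamma$. It remains to prove the claim.

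\paragraph{Step 2: A hypercontractive tilt.}
Increasing $u_1$ and $u_2$ if necessary, assume that both are probability measures. For $l=1,2$, let $w_l$ be the average of $u_l$, the $l$th marginal of $\nu$, and the uniform distribution. Choose $f,g\ge0$ to maximize $\E_\nu[f(i)g(j)]$ subject to $\|f\|_{L^p(w_1)}=\|g\|_{L^p(w_2)}=1$. The maximum $\theta$ is at least $1$. Since $w_l\ge1/(3n)$ pointwise, we have $f,g\le(3n)^{1/p}$, and therefore
\begin{equation}\label{EqSecond}
\int f^2\,dw_1\le(3n)^\zeta,\qquad\int g^2\,dw_2\le(3n)^\zeta .
\end{equation}

Define the probability measures $\tilde\nu=fg\nu/\theta$, $\tilde w_1=f^pw_1$ and $\tilde w_2=g^pw_2$. Write $\tilde\E$ for expectation under $\tilde\nu$. By maximality, all $\varphi,\chi\ge0$ satisfy
\[
\tilde\E[\varphi(i)\chi(j)]\le\|\varphi\|_{L^p(\tilde w_1)}\|\chi\|_{L^p(\tilde w_2)} .
\]
Equality holds at $\varphi=\chi=1$. Differentiating there shows that $\tilde w_1$ and $\tilde w_2$ are the marginals of $\tilde\nu$.

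Hence both conditional expectation operators of $\tilde\nu$ map $L^p$ to $L^{p^*}$ with norm at most $1$. Applying this to $|\varphi|^{x/p}$ and using Jensen's inequality, we obtain
\begin{equation}\label{EqHyper}
\text{both operators map $L^x$ to $L^{\rho x}$ with norm at most $1$, for every $x\ge p$.}
\end{equation}

\paragraph{Step 3: One subspace suffices.}
Let $\tau=n^{-\gamma/2}$. Given $V$, write $y_j=a_j-P_Va_j$ and $C=\tilde\E[y_jy_j^\top]$. Adding $a_j$ to $V$ lowers $\mathrm{tr}\,C$ by at least $y_j^\top Cy_j$. The average of this quantity under $\tilde w_2$ is $\mathrm{tr}\,C^2\ge\|C\|^2$. Start from $V=\{0\}$, where $\mathrm{tr}\,C\le1$, and add vectors greedily. After at most $\tau^{-2}=n^\gamma$ additions we reach $\|C\|\le\tau$. Fix this $V$.

Let $z_1,\dots,z_n$ be any vectors of norm at most $1$, and put $h(i,j)=\langle z_i,y_j\rangle$. We show that
\begin{equation}\label{EqDirection}
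\tilde\E\,h^2\le2\sigma,\qquad\text{where }\sigma=n^{-2\gamma'} .
\end{equation}
Define $\mathcal K:L^2(\tilde w_2)\to L^2(\tilde w_1)$ by $(\mathcal K\varphi)(i)=\tilde\E[h(i,j)\varphi(j)\mid i]$. Since $|h|\le1$, both $\mathcal K$ and its adjoint satisfy the bounds in~\eqref{EqHyper}. Let $\varphi_l$ be an orthonormal eigenbasis of $\mathcal K^*\mathcal K$, with eigenvalues $\sigma_l^2\le1$. Let $N$ be the number of indices $l$ with $\sigma_l\ge\sigma$.

A unit function $\varphi$ in the span of these $N$ eigenfunctions equals $(\mathcal K^*\mathcal K)^k\chi$ for some $\chi$ with $\|\chi\|_2\le\sigma^{-2k}$. With $x=2\rho^{2k}$, it follows that $\|\varphi\|_x\le\sigma^{-2k}$. In particular, $\varphi(j)^2\le\sigma^{-4k}\tilde w_2(j)^{-2/x}$ for each $j$ in the support of $\tilde w_2$. The supremum of $\varphi(j)^2$ over such $\varphi$ is $\sum_{l:\sigma_l\ge\sigma}\varphi_l(j)^2$. Integrating over $j$ and using concavity,
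\[
N\le\sigma^{-4k}\sum_j\tilde w_2(j)^{1-2/x}\le\sigma^{-4k}n^{2/x}\le n^{\gamma/4}.
\]

The coefficients $\hat y_l=\tilde\E[y_j\varphi_l(j)]$ satisfy $\|\hat y_l\|^2\le\|C\|\le\tau$ and $\sum_l\|\hat y_l\|^2\le1$. Applying $\mathcal K$ to the vector-valued function $j\mapsto y_j$, we get
\[
(\tilde\E h^2)^2=\big(\tilde\E\langle z_i,(\mathcal Ky)(i)\rangle\big)^2\le\sum_l\sigma_l^2\|\hat y_l\|^2\le\sigma^2+N\tau\le2\sigma^2 .
\]
This proves~\eqref{EqDirection}.

Now let $z_i$ run through an orthonormal basis of $U_i$, padded with zeros, and sum. This gives $\tilde\E\|P_{U_i}y_j\|^2\le2n^{-\gamma'}$. By Markov's inequality, the set $S$ of pairs that satisfy~\eqref{EqShared} for this $V$ has $\tilde\nu(S)\ge3/4$ for large $n$.

\paragraph{Step 4: Rounding.}
Let $R=24(3n)^\zeta$. By~\eqref{EqSecond}, $\theta\ge1$ and the definition of $w_1$,
\[
\tilde\nu(f>Rg)\le\E_\nu[f^2]/R\le3(3n)^\zeta/R=1/8 .
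\]
The same bound holds with $f$ and $g$ exchanged. For $x>0$, consider the block $(A_x,B_x,V)$ with $A_x=\{f^2>x\}$ and $B_x=\{g^2>x\}$. Then
\[
\int_0^\infty\nu\big(S\cap(A_x\times B_x)\big)\,dx=\E_\nu\big[\mathbf 1_S\min\{f,g\}^2\big]=\theta\,\tilde\E\Big[\mathbf 1_S\min\Big\{\frac fg,\frac gf\Big\}\Big]\ge\frac1{2R}.
\]
On the other hand,~\eqref{EqSecond} gives
\[
\int_0^\infty\big(u_1(A_x)+u_2(B_x)\big)\,dx\le6(3n)^\zeta .
\]
Since $12R(3n)^\zeta=288(3n)^{\gamma/4}<n^{\gamma/2}$ for large $n$, some $x$ satisfies~\eqref{EqClaim}. \qed

\subsection{Proof of Lemma~\ref{LemSplit}}

Let $W'$ be an independent copy of $W$. Put $c_1=\sqrt{r/(r+r')}$ and $c_2=\sqrt{r'/(r+r')}$. Then
\[
X^{(1)}=c_1X+c_2W',\qquad X^{(2)}=c_2X-c_1W'
\]
have the required laws and are independent given $H$.

For any $B$, the summary $BX^{(1)}$ is a randomized function of $BX$, which gives monotonicity. Likewise, the pair $(BX^{(1)},X_i^{(2)})$ is a randomized function of $(BX,X_i)$. Its two components are independent given $H_i$, because $X_i^{(2)}$ involves no other label. Their divergences therefore add, and the second equals $r'L/\Sigma_{ii}\ge r'L$. \qed

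\end{document}
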